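\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calC}{\mathcal{C}}

\title{Deterministic Reordering Buffers with a\\ Poly-Log Competitive Ratio in Every Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In reordering buffer management, a server processes a stream of requests in a metric space and may use a buffer of size $k$ to change their order. The known algorithms for general metrics, with or without tree embeddings, lose a logarithmic factor in the number of points or in the aspect ratio. To our knowledge, no competitive ratio of $o(k)$ independent of the metric was known, even on the line and even with randomization.

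\smallskip
We give a deterministic poly-time algorithm that is $O(\log^5 k)$-competitive in \emph{every} metric space. Together with the known lower bound for uniform metrics, this shows that the optimal deterministic competitive ratio is $(\log k)^{\Theta(1)}$.

\smallskip
Instead of embedding the metric, we use the fact that a curve of finite length is almost straight at almost all scales. Our algorithm is designed so that its potentially wasteful moves can be charged to places where the optimal server's path bends or changes pace.
\end{abstract}

\tableofcontents

\section{Introduction}

The standard way to carry an online algorithm from trees to general metrics is to embed the metric into a random tree \cite{FRT}. This has two side effects. The resulting algorithm is guaranteed to work only against oblivious adversaries, and its competitive ratio gains a factor of $\log n$, where $n$ is the number of points. Haeupler, Hershkowitz and Zuzic \cite{HHZ} introduced copy tree embeddings to address the first side effect, and they named reordering buffer management as an especially promising next target. In this paper we remove both side effects for that problem.

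Reordering buffer management was introduced by R\"acke, Sohler and Westermann \cite{RSW}. Requests arrive one at a time at points of a metric space, and a server must visit each of them. Requests may wait in a buffer of size $k$. The goal is to minimize the distance the server travels. Serving requests in their order of arrival is $O(k)$-competitive, and on uniform metrics one can do exponentially better \cite{RSW,EW,ACER}.

On other metrics, improvements over $O(k)$ have depended on the metric. Englert, R\"acke and Westermann \cite{ERW} used tree embeddings to obtain a randomized $O(\log n\log^2 k)$-competitive algorithm, which Englert and R\"acke \cite{ER} improved to $O(\log n\log k)$. Kohler and R\"acke \cite{KR} avoided embeddings and obtained $O(\log\Delta+\min\{\log n,\log k\})$, where $\Delta$ is the aspect ratio. Even on $n$ evenly spaced points of a line, the best ratio we know of is the $O(\log n)$ of Gamzu and Segev \cite{GS}. Once $n$ and $\Delta$ are exponential in $k$, none of these bounds beats $O(k)$. This leaves a basic question: is a ratio poly-logarithmic in $k$ alone possible?

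There is a concrete obstacle. Suppose the optimal server walks along a line, keeping one pending request ahead of it at each of the scales $1,2,4,\dots$. It serves these requests for free as it reaches them. An algorithm that is short of $j$ buffer slots must fetch $j$ of them early, and each of those $j$ scales costs about as much as the whole walk. Bienkowski et al.\ \cite{Down} used such instances to show that shrinking the buffer by a constant factor can raise the \emph{offline} optimum by $\Omega(\log n)$. Thus any analysis that tolerates a slightly larger optimal buffer, as that of \cite{KR} does, has to pay for the number of scales. To avoid this, one must account for the buffer exactly and do no unnecessary work at almost all scales.

\subsection{Our Contributions}

We answer the above question affirmatively, without randomization.

\begin{theorem}\label{thm:main}
There is a deterministic poly-time algorithm for reordering buffer management with buffer size $k\ge2$ that is $O(\log^5k)$-competitive in every metric space.
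\end{theorem}

The guarantee has no additive term, and the hidden constant is absolute. The metric may be infinite and need not be known in advance, since the algorithm only uses distances among the start point and the requests it has seen. Because the algorithm is deterministic, it works against adaptive adversaries. It is also an offline $O(\log^5k)$-approximation.

Adamaszek, Czumaj, Englert and R\"acke \cite{ACER} proved a deterministic lower bound of $\Omega(\sqrt{\log k/\log\log k})$ on uniform metrics. We therefore obtain the following.

\begin{corollary}
The best competitive ratio that a deterministic algorithm can guarantee on all metric spaces is $(\log k)^{\Theta(1)}$.
\end{corollary}

The proof of Theorem~\ref{thm:main} has four ingredients.

\textbf{Ingredient 1: A Trail and Sweeps (Sections~\ref{sec:trail} and~\ref{sec:sweeps}).}
The optimal server must serve most of any $2k$ consecutive requests by the time the last of them has arrived. This reveals its approximate position in hindsight. We join these estimates into a \emph{trail} of length $O(\OPT)$. When the trail moves away from a pending request, the server makes a \emph{sweep} to collect it, so that requests which the optimum served in passing do not pile up behind us.

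\textbf{Ingredient 2: Pressure (Section~\ref{sec:pressure}).}
While the buffer is full we raise a counter called the \emph{pressure}. A set of $w$ requests costing $Z$ may be served once per $Z/w$ units of pressure, provided the trail has barely moved during the last $Z/w$ units. This proviso keeps us from fetching requests that the optimum is steadily approaching.

\textbf{Ingredient 3: A Detour Lemma (Section~\ref{sec:detours}).}
We show that the detours made by a curve, summed over \emph{all} scales, are bounded in terms of its length. The lemma needs the triangle inequality only for triples taken in time order. We can therefore also apply it to ``distance minus pressure,'' where a detour is a change of pace rather than of direction.

\textbf{Ingredient 4: Exact Accounting (Section~\ref{sec:analysis}).}
When the pressure rises, we have more pending requests than the optimum. So, measured in pressure, our total lateness relative to the optimum exceeds our total earliness. We bound lateness by a poly-log multiple of our cost, and our cost by a much smaller multiple of earliness plus lateness. Both bounds hold up to terms controlled by the detour lemma, and together they give the theorem.

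\section{Additional Related Work}

\subsection{Reordering Buffers}

Uniform metrics are well understood. The deterministic ratio is at most $O(\sqrt{\log k})$ \cite{ACER}, and the randomized ratio is $\Theta(\log\log k)$ \cite{ACER,AR}. Englert and Westermann \cite{EW} gave an $O(\log k)$-competitive algorithm for weighted stars. Khandekar and Pandit \cite{KP} began the study of the line. Barman, Chawla and Umboh \cite{BCU} gave offline approximations that use a larger buffer.

Letting counters grow while the buffer is full, and serving requests once the counters pay for the trip, goes back to \cite{RSW,EW,ERW}. Our pressure is a counter of this kind. It can also be viewed as a delay cost in the sense of online service with delay \cite{AGGP}, a problem for which Touitou \cite{Tou} gave a deterministic algorithm on general metrics with ratio logarithmic in $n$.

\subsection{Flatness of Curves}

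The principle that a curve of finite length is nearly straight at most locations and scales is the basis of Jones's traveling salesman theorem \cite{Jones}. Schul \cite{Schul} studied versions for metric spaces in terms of the slack in the triangle inequality. Our detour lemma is an elementary statement in this spirit. Its proof uses a penalized length, closely related to the truncated variation of a function \cite{Loc}. Our use of it for changes of pace is modeled on Dubins's upcrossing inequality for nonnegative martingales \cite{Dubins}. We prove everything we need from this area.

\section{Metric Notation and Assumptions}

The server starts at a point $p_0$ of a metric space $(X,d)$. Requests $1,\dots,N$ arrive in order at points $p_1,\dots,p_N$. A request is \emph{pending} from its arrival until the server serves it at its location. Whenever $k$ requests are pending, at least one must be served before the next arrives. When the input ends, all remaining requests must be served. We write $\OPT$ for the optimal offline cost.

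The customary formulation keeps the buffer full and serves exactly one request per step. Both formulations allow the same service orders, namely those in which the $m$th served request has index at most $m+k-1$. An online algorithm in our formulation chooses its $m$th request before request $m+k$ arrives, so it can be simulated in the customary one at the same cost.

We join every two points $p,q\in X$ by an edge of length $d(p,q)$ and let the server move continuously along these edges. Distances within $X$ do not change. The real server skips the interior points of edges, which cannot increase its cost.

For a nonempty set $S$ of requests, $\MST(S)$ is the weight of a minimum spanning tree on their locations, and $d(x,S):=\min_{j\in S}d(x,p_j)$. A \emph{rank} is a number $2^i$ with $i\in\mathbb Z$.

Let $C_0$ be a sufficiently large absolute constant, and let $\ell\ge 2$ be the least integer with $2^\ell\ge C_0k^2\ell^2$. Then $\ell=\Theta(\log k)$. We set
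\[
K:=2^\ell,\qquad P:=C_0\ell^2,\qquad \eta:=\frac1{2\ell},\qquad \mu:=\frac1{8000P}.
\]
Note that $K\ge k^2P$. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$ that does not depend on $C_0$. The same convention applies to $O(\cdot)$ inside the proofs of lemmas.

Our algorithm uses one external result, and only to run in polynomial time.

\begin{theorem}[Garg \cite{Garg}]\label{thm:garg}
There is a deterministic poly-time algorithm which, given a complete graph with nonnegative edge weights, a vertex $v$ and an integer $m$ at most the number of vertices, finds a tree that contains $v$ and at least $m$ vertices and has at most twice the minimum weight of such a tree.
\end{theorem}

\section{The Algorithm}\label{sec:alg}

The algorithm maintains the server's position $s$, a point $c$ called the trail, and the pressure $\tau$. Initially $s=c=p_0$ and $\tau=0$. After each arrival it does the following.
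\begin{enumerate}
\item If $k$ requests are pending, it raises the pressure and performs one \emph{service} (Section~\ref{sec:pressure}).
\item If the arrival completes a block, it moves the trail and performs \emph{sweeps} along the way (Sections~\ref{sec:trail} and~\ref{sec:sweeps}).
\end{enumerate}
When the input ends, the server returns to the trail. It then serves all remaining requests by traversing a minimum spanning tree on them and its own position. We call this the \emph{cleanup}.

We think of the algorithm as running in continuous time, and write $s(t)$, $c(t)$ and $\tau(t)$ for the values at time $t$. Sweeps are round trips. We treat them and the cleanup as instantaneous and do not include them in the curve $s(\cdot)$.

\subsection{The Trail}\label{sec:trail}

Split the input into \emph{blocks} of $2k$ consecutive requests. The last block is incomplete and possibly empty. Let $c_0:=p_0$. For a complete block $b\ge1$, let $c_b$ be the location of a request in the block that minimizes the radius of a ball around it containing $k$ requests of the block.

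During block $b$ the trail rests at $c_{b-1}$. When the block is complete, the server returns to $c_{b-1}$. Then the trail and the server move together along the edge to $c_b$. We call this a \emph{transit}. At the start and at the end of a transit, all pending requests at the server's location are served for free.

\subsection{Sweeps}\label{sec:sweeps}

For a request $j$ that has arrived by time $t$, let $f_j(t):=d(c(t),p_j)$. Let $y$ be a rank. During a transit, a \emph{rank-$y$ sweep} is due at time $t$ if some pending request $j$ satisfies
\[
f_j(t)=100y\qquad\text{and}\qquad f_j(u)\le y
\]
for some time $u\le t$ that is no earlier than both the arrival of $j$ and the previous rank-$y$ sweep. We say that $j$ \emph{triggers} the sweep. As long as some sweep is due, we perform one.

To perform a rank-$y$ sweep, list the pending requests within distance $200y$ of $c(t)$. Add them one at a time to a set $U$ until $\MST(U)\ge500y$ or the list is exhausted. Then serve $U$ and return to $c(t)$. Each addition raises $\MST(U)$ by at most $400y$, so the sweep costs $O(y)$. The sweep is \emph{saturated} if $\MST(U)\ge500y$. An unsaturated sweep serves every pending request within distance $200y$.

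\begin{lemma}\label{lem:guarantee}
Suppose $j$ is pending throughout $[u,u']$, with $f_j(u)\le y$ and $f_j(u')>100y$. Then a rank-$y$ sweep occurs at some time in $[u,u')$ at which $f_j\le100y$.
\end{lemma}
\begin{proof}
Consider the first time after $u$ at which $f_j=100y$. This time belongs to a transit. If no rank-$y$ sweep has occurred since $u$, one is now due.
\end{proof}

\subsection{Pressure and Services}\label{sec:pressure}

The \emph{price} of a nonempty set $S$ of pending requests is
\[
z(S):=d(s,S)+20\cdot\MST(S).
\]
We only want to serve sets whose price is not due to a few outliers. We find such sets as follows.

A \emph{prefix} is a set consisting of the $i$ oldest pending requests, for some $i$. For each prefix $R$ and each $1\le m\le|R|$, we compute a set $S(R,m)\subseteq R$ of exactly $m$ requests such that
\begin{equation}\label{eq:approx}
z(S(R,m))\le2z(T)\qquad\text{for all $T\subseteq R$ with $|T|\ge m$.}
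\end{equation}
To do so, apply Theorem~\ref{thm:garg} to the complete graph on $R$ with every choice of $v$. Prune leaves other than $v$ until $m$ vertices remain, and keep the set of least price. Taking $v$ to be the request of $T$ nearest to $s$ proves \eqref{eq:approx}. We call $S(R,m)$ a \emph{candidate} if
\[
z\bigl(S(R,\lceil(1-\eta)m\rceil)\bigr)\ge\tfrac12\, z(S(R,m)).
\]

\begin{lemma}\label{lem:cand}
Candidates have the following properties.
\begin{enumerate}
\item \textbf{Robustness:} If $S$ is a candidate and $T\subseteq S$ has $|T|\ge(1-\eta)|S|$, then $z(T)\ge z(S)/4$.
\item \textbf{Existence:} Let $G$ be a nonempty subset of a prefix $R$. There is a set $S\subseteq R$ with $|G|/2\le|S|\le|G|$ and $z(S)\le2z(G)$ such that $S$ is a candidate or $z(S)\le2z(G)/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Robustness follows from \eqref{eq:approx}, applied with $\lceil(1-\eta)|S|\rceil$ in place of $m$, and the definition of a candidate.

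For existence, let $m_0:=|G|$ and $m_{i+1}:=\lceil(1-\eta)m_i\rceil$. Then $m_\ell\ge(1-\eta)^\ell|G|\ge|G|/2$, and $z(S(R,m_0))\le2z(G)$. Whenever $S(R,m_i)$ is not a candidate, the price of $S(R,m_{i+1})$ is less than half its price. Take the first candidate among $S(R,m_0),\dots,S(R,m_{\ell-1})$, or $S(R,m_\ell)$ if there is none.
\end{proof}

A candidate $S$ of positive price has \emph{class} $(Z,w)$, where $Z$ and $w$ are the ranks with $Z\le z(S)<2Z$ and $w\le|S|<2w$. The \emph{period} of this class is $\pi:=Z/w$. The \emph{age} of a pending request is the increase in pressure since its arrival. For $0\le v\le\tau$, let $t[v]$ be the latest time so far at which the pressure was $v$.

When $k$ requests are pending, we raise $\tau$ continuously until one of the following two rules applies. We then perform one service, preferring the first rule.

\textbf{Cheap service.} Some pending request $j$ has $d(s,p_j)\le k\cdot\age(j)/K$. The server moves to $p_j$ and serves $j$.

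\textbf{Regular service.} Some candidate $S$, of class $(Z,w)$ and period $\pi\le\tau$, satisfies both of the following:
\begin{enumerate}
\item[(R1)] no regular service of class $(Z,w)$ was performed at a pressure greater than $\tau-\pi$;
\item[(R2)] $d\bigl(c(t[\tau-\pi]),\,c\bigr)\le\mu Z$.
\end{enumerate}
The server moves to the nearest request of $S$ and serves all of $S$ by traversing its minimum spanning tree. This costs at most $z(S)<2Z$.

After either kind of service, the server stays at the location of a request it has just served.

\subsection{Running Time}

While the pressure rises, the server, the pending requests and the candidates do not change. The point $c(t[\tau-\pi])$ is a right-continuous step function of $\tau$ whose values are among the $c_b$. The cheap rule eventually applies. So there is a first pressure at which some rule applies, and it can be computed by examining the $k$ pending requests and the at most $k^2$ candidates.

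During a transit each $f_j$ is the minimum of two linear functions, and requests at the endpoints of the transit are served for free. So only polynomially many ranks, in the bit length of the distances, can have a sweep due, and the next due time is easy to compute. Every sweep and every service serves at least one request. Hence the algorithm runs in polynomial time.

\section{Charging Detours to a Curve}\label{sec:detours}

This section gives the two tools that let us sum over unboundedly many scales. Neither refers to the algorithm.

\subsection{The Detour Lemma}

\begin{definition}[Gap Function and Detour]
A \emph{gap function} on an interval of times assigns a number $\varphi(a,b)\ge0$ to all times $a\le b$, such that $\varphi(a,a)=0$ and $\varphi(a,b')\le\varphi(a,b)+\varphi(b,b')$ whenever $a\le b\le b'$. Its \emph{length} is the supremum of $\sum_i\varphi(t_{i-1},t_i)$ over all finite increasing sequences of times.

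A \emph{detour} with $m$ steps is a sequence $t_0\le\dots\le t_m$. Its \emph{span} is $[t_0,t_m]$ and its \emph{excess} is $\sum_{i=1}^m\varphi(t_{i-1},t_i)-\varphi(t_0,t_m)$.
\end{definition}

Every curve $\gamma$ defines the gap function $d(\gamma(a),\gamma(b))$, whose length is the length of $\gamma$.

We say that a family of intervals with positive weights has \emph{overlap} $Q$ if, for every integer $i$, each time lies in at most $Q$ of the intervals whose weight is in $[2^i,2^{i+1})$. Intervals of very different weights may be nested to any depth.

\begin{lemma}[Detour Lemma]\label{lem:detour}
Let $\varphi$ be a gap function of length $L$. Consider a finite family of detours, each with at most $M$ steps and with a positive weight no larger than its excess. If their spans have overlap $Q$, then their total weight is $O(Q\log(2M)\cdot L)$.
\end{lemma}
\begin{proof}
Let $\mathcal T$ be the finite set of times appearing in the detours. For a rank $\delta$, choose an increasing sequence $u_0<\dots<u_{q+1}$ in $\mathcal T$, starting at $\min\mathcal T$ and ending at $\max\mathcal T$, that maximizes
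\[
\sum_{i=0}^{q}\varphi(u_i,u_{i+1})-\delta q.
\]
Let $V(\delta)$ be the maximum and let $q(\delta)$ be the chosen $q$. We call $u_1,\dots,u_q$ the \emph{$\delta$-breakpoints}. We have $0\le V(\delta)\le L$. Using the same sequence with penalty $\delta/2$ gives $V(\delta/2)\ge V(\delta)+\delta q(\delta)/2$. Telescoping over all ranks,
\begin{equation}\label{eq:breaks}
\sum_\delta\delta\, q(\delta)\le2L.
\end{equation}

Suppose $a<b<b'$ lie in $\mathcal T$ and $(a,b')$ contains no $\delta$-breakpoint. Inserting these three times into the sequence raises its $\varphi$-sum by at least the excess of $(a,b,b')$, and raises the penalty by at most $3\delta$. Therefore:
\begin{equation}\label{eq:triple}
\text{if $(a,b,b')$ has excess greater than $3\delta$, then $(a,b')$ contains a $\delta$-breakpoint.}
\end{equation}

Now fix a detour of weight $y$, and remove any repeated times from it. Let $\Delta(y)$ be the set of ranks in $(y/(4M),2y)$. We process these ranks in increasing order. In stage $\delta$, we repeatedly delete an interior time that forms a triple of excess at most $\delta$ with its two current neighbors. Let $n_\delta$ be the number of interior times left after stage $\delta$.

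A deletion lowers the excess of the detour by exactly the excess of the triple. The first stage has $\delta\le y/(2M)$, so it lowers the excess by at most $y/2$. The stage that follows stage $\delta$ lowers it by at most $2\delta n_\delta$. If no interior time survives the last stage, the excess has dropped from at least $y$ to zero, so $\sum_\delta2\delta n_\delta\ge y/2$. Otherwise the last stage, which has $\delta\ge y$, satisfies $\delta n_\delta\ge y$. In both cases
\[
y\le4\sum_{\delta\in\Delta(y)}\delta\, n_\delta.
\]

After stage $\delta$, each interior time forms a triple of excess greater than $\delta$ with its neighbors. Taking every other such triple gives at least $n_\delta/2$ triples whose spans have disjoint interiors. By \eqref{eq:triple}, the span of the detour contains at least $n_\delta/2$ of the $(\delta/4)$-breakpoints.

Finally, we sum over all detours. A rank $\delta$ belongs to $\Delta(y)$ only for $y$ in $O(\log(2M))$ dyadic ranges, and for each range a breakpoint lies in at most $Q$ spans. So the total weight is $O(Q\log(2M))\cdot\sum_\delta\delta\, q(\delta/4)$, and \eqref{eq:breaks} completes the proof.
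\end{proof}

\subsection{The Loop Lemma}

Our sweeps will give rise to intervals that overlap heavily even within one rank. The next lemma handles this when the curve is nearly closed on each interval.

\begin{lemma}[Loop Lemma]\label{lem:loop}
Let $\gamma$ be a curve of length $L$. Consider a finite family of \emph{loops}. Each loop has a rank $y$, a closed time interval $W$ called its window, and a closed subinterval of $W$ called its stride. Suppose that:
\begin{enumerate}
\item the positions of $\gamma$ at the two ends of $W$ are within distance $400y$;
\item the positions at the two ends of the stride are at least $99y$ apart, and strides of equal rank have disjoint interiors;
\item $W$ contains a detour with at most $k$ steps and excess at least $100y$;
\item every time lies in $O(k)$ windows, counting all ranks.
\end{enumerate}
Then the sum of the ranks is $O(\ell^2L)$.
\end{lemma}
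\begin{proof}
By (4), the loops for which $\gamma$ has length at least $ky$ on $W$ have total rank $O(L)$. Discard them.

Fix a rank $y$. Among the remaining windows of rank $y$, choose a minimal subfamily with the same union. Each time lies in at most two chosen windows. For a chosen window $W$, let $m(W)\ge1$ be the number of remaining rank-$y$ strides that meet $W$. Every such stride meets some chosen window, so it suffices to bound the sum of $m(W)\cdot y$ over all ranks and all chosen windows.

At most four of the strides meeting $W$ are not contained in $W$, and fewer than $k$ are contained in it. So $m:=m(W)\le k+4$. If $m\ge9$, the detour through the ends of $W$ and of the strides inside it has excess at least $99y(m-4)-400y\ge my$. If $m\le8$, the detour from (3) has excess at least $my$. Either way, $W$ contains a detour with $O(k)$ steps to which we may give weight $my$.

Weights in one dyadic range come from $O(\ell)$ ranks $y$, so these detours have overlap $O(\ell)$. Lemma~\ref{lem:detour} bounds their total weight by $O(\ell^2L)$.
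\end{proof}

\section{Competitive Analysis}\label{sec:analysis}

In this section we prove Theorem~\ref{thm:main}. In Section~\ref{sec:ref} we merge the trail and the optimal solution into one curve and state three lemmas that imply the theorem. The remaining subsections prove these lemmas.

\subsection{The Reference Curve}\label{sec:ref}

Fix an input and an optimal solution. We define a curve $\gamma$ on the algorithm's time axis, starting at $p_0$. Each operation below gets its own interval of time.
\begin{itemize}
\item Immediately after an arrival, and before the algorithm acts, $\gamma$ visits in order the requests that the optimum serves before the next arrival. After the last arrival it visits all remaining ones.
\item At the end of each block, including the last, $\gamma$ returns to the trail while the server does.
\item During a transit, $\gamma$ moves with the trail.
\end{itemize}
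Let $Y_b$ be the time interval from the start of block $b$ to the end of its returns. Throughout $Y_b$ the trail rests at $c_{b-1}$, and $\gamma$ starts and ends there. Let $E_b$ be the length of $\gamma$ on $Y_b$, and let $L$ be its total length. Outside these intervals we have $\gamma=c=s$. In particular, the trail has length at most $L$.

\begin{lemma}\label{lem:L}
$L\le11\cdot\OPT$.
\end{lemma}
\begin{proof}
Let $\OPT_b$ be the distance the optimum travels in block $b$, and let $o_b$ be its position at the end of the block, with $o_0=p_0$.

Let block $b$ be complete. At most $k-1$ of its requests are pending for the optimum at its end. So at least $k+1$ of them lie on the optimum's path in the block, and the ball defining $c_b$ has radius at most $\OPT_b$. This ball contains $k$ requests of the block, so one of them lies on that path. Hence $d(c_b,o_b)\le2\OPT_b$.

For every block, $E_b\le2(d(c_{b-1},o_{b-1})+\OPT_b)$. The transit after a complete block has length at most $d(c_{b-1},o_{b-1})+\OPT_b+d(o_b,c_b)$. Summing over blocks gives the claim.
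\end{proof}

For a request $j$, let $r_j$ be its arrival time, $e_j$ the time at which $\gamma$ visits it, and $a_j$ the time at which the algorithm serves it. We say that $j$ is \emph{open} during $[r_j,\max\{a_j,e_j\}]$. Only $O(k)$ requests are open at any one time, and only $O(k)$ are open at some time in any one $Y_b$.

Define the \emph{lateness} and \emph{earliness} of $j$ by
\[
D_j:=\max\{0,\tau(a_j)-\tau(e_j)\},\qquad A_j:=\max\{0,\tau(e_j)-\tau(a_j)\}.
\]
Let $D$ and $A$ be their sums, and let $\tau_{\mathrm{end}}$ be the final pressure. While the pressure rises, the algorithm has $k$ pending requests and the optimum has at most $k-1$. Integrating the difference with respect to pressure gives
\begin{equation}\label{eq:exact}
D-A\ge\tau_{\mathrm{end}}.
\end{equation}
This is the step that uses the equality of the two buffer sizes.

Let $\calZ$ be the sum of $Z$ over all regular services, $\calC$ the cost of all cheap services, and $\Lambda$ the length of the curve $s$. The ages of all requests at their service times sum to $k\tau_{\mathrm{end}}$. So by \eqref{eq:exact},
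\begin{equation}\label{eq:cheap}
\calC\le k^2\tau_{\mathrm{end}}/K\le D/P.
\end{equation}
A return to the trail costs no more than the services of its block, so
\begin{equation}\label{eq:lambda}
\Lambda\le2(2\calZ+\calC)+L.
\end{equation}
Finally, let $h(t):=d(s(t),\gamma(t))$. This function is continuous and has total variation at most $\Lambda+L$. It is zero during transits and at the cleanup.

\begin{lemma}[Sweeps]\label{lem:sweeps}
The sum of the ranks of all sweeps is $O(\ell^2L)$.
\end{lemma}

\begin{lemma}[Regular Services]\label{lem:services}
$\calZ\lesssim(\ell/P)\cdot D+P^2\ell L$.
\end{lemma}

\begin{lemma}[Lateness]\label{lem:late}
$D\lesssim\ell(\calZ+\Lambda)+P\ell^3L$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:cheap}, \eqref{eq:lambda} and Lemmas~\ref{lem:services} and~\ref{lem:late},
\[
\calZ+\Lambda\;\lesssim\;\frac\ell P\,D+P^2\ell L\;\lesssim\;\frac{\ell^2}P(\calZ+\Lambda)+(\ell^4+P^2\ell)L.
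\]
We have $\ell^2/P=1/C_0$, and the hidden constant does not depend on $C_0$. For large $C_0$ we can therefore absorb the first term into the left side, which gives $\Lambda\lesssim P^2\ell L=C_0^2\ell^5L$.

The sweeps cost $O(\ell^2L)$ by Lemma~\ref{lem:sweeps}. The cleanup costs at most $2L$, because all requests and the final position of the trail lie on $\gamma$. By Lemma~\ref{lem:L}, the total cost is $O(\log^5k)\cdot\OPT$.
\end{proof}

\subsection{Bounding the Cost of Sweeps}

Roughly, a sweep serves requests that the trail approached and then left. Either the optimum made a side trip to serve them, or it came near them twice. Both possibilities are visible in $\gamma$.

\begin{proof}[Proof of Lemma~\ref{lem:sweeps}]
Consider a rank-$y$ sweep at time $t$, triggered by $j$ and serving $U$. Let $t^-$ be the time of the previous rank-$y$ sweep, or the initial time if there is none. Let $u$ be the last time before $t$ with $f_j(u)\le y$. Then $u\ge\max\{r_j,t^-\}$.

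We have $y\le f_j\le100y$ on $[u,t]$, since otherwise a rank-$y$ sweep would have occurred in $(u,t)$. The trail moves immediately after $u$, so $\gamma(u)=c(u)$. Also $\gamma(t)=c(t)$. Thus $99y\le d(\gamma(u),\gamma(t))\le101y$. We use the first of the following cases that applies.

\textbf{Case 1: the sweep is saturated.} We define a loop with stride $[u,t]$. Its window is the smallest interval containing $u$, $t$ and $e_i$ for all $i\in U$. At each of these times $\gamma$ is within $200y$ of $c(t)$, which gives condition (1) of Lemma~\ref{lem:loop}. The times $e_i$, in order, form a detour of excess at least $\MST(U)-400y\ge100y$.

In all remaining cases the sweep is unsaturated, so $j\in U$.

\textbf{Case 2: the previous rank-$y$ sweep exists and is saturated.} We charge $y$ to that sweep.

\textbf{Case 3: $f_j\le y/2$ at some time in $[\max\{r_j,t^-\},t]$.} By Lemma~\ref{lem:guarantee}, a rank-$(y/2)$ sweep occurs in $[t^-,t)$ while $j$ is pending and $f_j\le50y$. That sweep did not serve $j$, so it is saturated. We charge $y$ to it.

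\textbf{Case 4: $t^-\le e_j<t$.} Let $Y_b$ contain $e_j$. Since Case 3 does not apply, $E_b\ge2f_j(e_j)>y$. We charge $y$ to block $b$. No sweep occurs in the interior of $Y_b$, so the block is charged at most once per rank. Its total charge is at most $2E_b$.

\textbf{Case 5: $e_j\ge t$.} We define a loop with window $[u,e_j]$ and stride $[u,t]$. The ends of the window are within distance $y$. The detour $(u,t,e_j)$ has excess at least $99y+100y-y$.

\textbf{Case 6: $e_j<t^-$.} Then $j$ was pending at the previous rank-$y$ sweep, which was unsaturated and did not serve it. So $f_j(t^-)>200y$. We define a loop with window $[e_j,u]$ and stride $[t^-,u]$. The ends of the window are within distance $y$, and the ends of the stride are at least $199y$ apart. The detour $(e_j,t^-,u)$ has excess at least $200y+199y-y$.

Each saturated sweep is charged at most once in Case 2 and once in Case 3, for at most three times its own rank. Case 4 contributes at most $2L$. So it remains to bound the loops of Cases 1, 5 and 6.

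The stride of a sweep lies in $[t^-,t]$, so strides of equal rank have disjoint interiors. To check condition (4) of Lemma~\ref{lem:loop}, fix a time $t'$ in the window of a sweep. Then at least one of the following holds.
\begin{itemize}
\item Some request served by that sweep is open at $t'$. Each request is served only once, so this accounts for $O(k)$ windows.
\item We have $t'\in[u,t]$. Then the triggering request $j$ is open at $t'$ and $y\le f_j(t')\le100y$. An open request can play this role for at most seven ranks and at most two sweeps of each rank. This also accounts for $O(k)$ windows.
\end{itemize}
Lemma~\ref{lem:loop} now gives the claim.
\end{proof}

\subsection{Three Kinds of Batches}

The two remaining lemmas both group requests and then examine how $\gamma$ behaves while it visits a group. We isolate their common part.

\begin{definition}[Batch]
A \emph{batch} consists of a nonempty set $G$ of at most $k$ requests, a closed time interval $W$, and a weight $y>0$. We require that $e_j\in W$ for all $j\in G$, and that at every time in $W$ some request of $G$ is open. The batch is:
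\begin{enumerate}
\item \textbf{quiet} if $\diam\,\gamma(W)\le y$ and $\MST(G)\le2y$;
\item \textbf{traveling} if $\diam\,\gamma(W)>y$ and $d(\gamma(t),c(t))\le y/1000$ for all $t\in W$;
\item \textbf{rough} otherwise.
\end{enumerate}
\end{definition}

In a traveling batch we have $\diam\,c(W)\ge0.998y$. Consequently,
\begin{equation}\label{eq:travel}
\text{for every $t\in W$ there is a $u\in W$ with $d(c(t),c(u))\ge0.499y$.}
\end{equation}

\begin{lemma}\label{lem:rough}
In a family of batches with disjoint request sets and overlap $Q$, the rough batches have total weight $O(Q\ell L)$.
\end{lemma}
\begin{proof}
Suppose first that a rough batch has $\diam\,\gamma(W)\le y$. Then $\MST(G)>2y$, so the times $e_j$ for $j\in G$ form a detour of excess greater than $y$. By Lemma~\ref{lem:detour}, these batches have total weight $O(Q\ell L)$.

Every other rough batch has $\diam\,\gamma(W)>y$, and $W$ meets some $Y_b$ with $E_b>y/1000$. Assign the batch to such a block $b$. One of its requests is open at some time in $Y_b$, so $O(k)$ batches are assigned to $b$. Those with $y\le E_b/k$ therefore have total weight $O(E_b)$.

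The rest have weights in $O(\ell)$ dyadic ranges. Fix one range. For batches with $W\subseteq Y_b$, the weight is less than the length of $\gamma$ on $W$, so their total weight is at most $QE_b$. Each other window contains an endpoint of $Y_b$. There are at most $2Q$ of these, each of weight less than $1000E_b$. Summing over ranges and blocks gives $O(Q\ell L)$.
\end{proof}

\subsection{Bounding the Cost of Regular Services}

Suppose the optimum serves most requests of a regular service at about the same pressure as we do. If the optimum is nearly stationary meanwhile, then our move brings us closer to it. If it travels, then by (R2) it has changed pace.

\begin{proof}[Proof of Lemma~\ref{lem:services}]
Consider a regular service that starts at time $t$ and serves a candidate $S$ of class $(Z,w)$ and period $\pi$. Let
\[
T:=\{j\in S:\ |\tau(e_j)-\tau(t)|\le P\pi\}.
\]
We call the service \emph{timely} if $|T|\ge(1-\eta)|S|$.

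\textbf{Untimely services.} An untimely service has $\sum_{j\in S}(A_j+D_j)\ge\eta w\cdot P\pi=\eta PZ$. By \eqref{eq:exact} we have $A\le D$. So untimely services contribute at most $2D/(\eta P)=4\ell D/P$ to $\calZ$.

For a timely service, form the batch with request set $T$, weight $y:=Z/1000$, and window $W$ equal to the smallest interval containing $t$ and all $e_j$ for $j\in T$. On $W$ the pressure is within $P\pi$ of $\tau(t)$. By (R1), services of one class are at least $\pi$ apart in pressure. So each time lies in $O(P)$ windows of one class. There are $O(\ell)$ values of $w$, so these batches have overlap $O(P\ell)$.

\textbf{Rough batches.} By Lemma~\ref{lem:rough}, these contribute $O(P\ell^2L)$.

\textbf{Traveling batches.} Fix $w$ and let $\lambda:=w/(4000P)$. For times $a\le b$ define
\[
\varphi(a,b):=\max\bigl\{0,\ d(c(a),c(b))-\lambda(\tau(b)-\tau(a))\bigr\}.
\]
This is a gap function of length at most $L$. For a service of class $(Z,w)$ we have
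\[
\lambda\pi=2\mu Z,\qquad\lambda P\pi=y/4,\qquad\mu Z=y/(8P)\le y/100.
\]
Let $t_0:=t[\tau(t)-\pi]$. By (R2), $d(c(t_0),c(t))\le\mu Z$, so $\varphi(t_0,t)=0$. By \eqref{eq:travel}, there is a $u\in W$ with $d(c(t),c(u))\ge0.499y$. We claim that the times $t_0$, $t$ and $u$, taken in increasing order, form a detour for $\varphi$ of excess at least $\mu Z$.
\begin{itemize}
\item If $t_0<u<t$, the excess is at least $\varphi(u,t)\ge0.499y-2\mu Z\ge\mu Z$.
\item If $u>t$, then $\varphi(t,u)\ge0.499y-y/4>\mu Z$. Extending $[t,u]$ to $[t_0,u]$ adds at most $\mu Z$ to the distance term and exactly $2\mu Z$ to the pressure term. So $\varphi(t_0,u)\le\varphi(t,u)-\mu Z$.
\item If $u<t_0$, then $\varphi(u,t_0)\ge0.499y-\mu Z-y/4>\mu Z$. In the same way, $\varphi(u,t)\le\varphi(u,t_0)-\mu Z$.
\end{itemize}
Give this detour weight $\mu Z$. On its span the pressure is within $P\pi$ of $\tau(t)$, so for fixed $w$ these detours have overlap $O(P)$. Lemma~\ref{lem:detour} gives $\sum\mu Z\lesssim PL$, that is, $\sum Z\lesssim P^2L$. Summing over $w$, traveling batches contribute $O(P^2\ell L)$.

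\textbf{Quiet batches.} By robustness (Lemma~\ref{lem:cand}), $z(T)\ge Z/4$ at time $t$. Since $\MST(T)\le2y$, we get $d(s(t),T)\ge Z/4-40y$. Every request of $T$ is within distance $y$ of $\gamma(t)$. So before the service,
\[
h\ge Z/4-41y=0.209Z.
\]
The curve $\gamma$ does not move during the service. The server ends at a request of $S$, and $\MST(S)\le z(S)/20<Z/10$. So after the service,
\[
h\le Z/10+y=0.101Z.
\]
Thus each such service lowers $h$ by at least $Z/10$.

The function $h$ starts at zero, is nonnegative, and is reset to zero at the end of each block. Its other increases come from moves of $\gamma$, from cheap services, and from the other regular services. Hence
\[
\frac1{10}\sum_{\text{quiet}}Z\;\le\;L+\calC+2\sum_{\text{other regular}}Z.
\]
Combining the four bounds with \eqref{eq:cheap}, and using $\ell\le P$, proves the lemma.
\end{proof}

\subsection{Bounding Lateness}

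Suppose we hold a group of requests long after the optimum has served them. We show that there must be a reason that can be paid for. Either a sweep occurs, the server is far from the optimum, (R1) fails because of other services, or $\gamma$ makes a detour or a large side trip.

\begin{proof}[Proof of Lemma~\ref{lem:late}]
For each request $j$ with $D_j>0$, let $\alpha$ be the rank with $4\alpha\le D_j<8\alpha$. Let $i$ be the least integer with $i\alpha\ge\tau(e_j)+\alpha$. We group these requests by the pair $(\alpha,i)$. For a group $G$, define
\[
J:=[i\alpha,(i+1)\alpha],\qquad x:=\alpha|G|,\qquad y:=\mu x/48,\qquad W:=\bigcup_{j\in G}[e_j,a_j].
\]
Then $D\le8\sum_Gx$. Every $j\in G$ satisfies
\[
(i-2)\alpha<\tau(e_j)\le(i-1)\alpha\qquad\text{and}\qquad(i+2)\alpha<\tau(a_j)<(i+7)\alpha.
\]
So all of $G$ is pending, with age at least $\alpha$, whenever the pressure is in $J$. In particular, $|G|\le k$ and $W$ is an interval. Thus $(G,W,y)$ is a batch.

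For a fixed $\alpha$, each time lies in $O(1)$ of these windows. For $x$ in a fixed dyadic range, there are $O(\ell)$ possible values of $\alpha$. So these batches have overlap $O(\ell)$.

\textbf{Rough batches.} By Lemma~\ref{lem:rough} these have $\sum y\lesssim\ell^2L$. Hence $\sum x\lesssim P\ell^2L$.

\textbf{Traveling batches.} Take a time $t$ whose pressure is in $J$, and let $u\in W$ be given by \eqref{eq:travel}. Some $j\in G$ has both $t$ and $u$ in $[e_j,a_j]$. For this request, $f_j(e_j)\le y/1000$ and $\max\{f_j(t),f_j(u)\}>0.24y$.

Let $y_0$ be the rank in $[y/1000,y/500)$, so that $100y_0<0.2y$. By Lemma~\ref{lem:guarantee} and the continuity of $f_j$, a rank-$y_0$ sweep occurs in $W$. We charge $y$ to this sweep. Each sweep is charged by $O(\ell)$ batches. By Lemma~\ref{lem:sweeps}, $\sum y\lesssim\ell^3L$, and hence $\sum x\lesssim P\ell^3L$.

\textbf{Quiet batches in which $h\ge x/16$ somewhere in $W$.} The window $W$ ends at $a_j$ for some $j\in G$. If $j$ is served by a cheap or regular service, then $s(a_j)=p_j=\gamma(e_j)$, so $h(a_j)\le y$. Otherwise $j$ is served during a transit or in the cleanup, so $h(a_j)=0$.

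Let $x\in[2^q,2^{q+1})$. Since $y\le x/64$, the function $h$ crosses the whole band $[2^{q-5},2^{q-4}]$ during $W$. These bands have disjoint interiors for different $q$, and the windows for one $q$ cover each time $O(\ell)$ times. So $\sum x$ is at most $O(\ell)$ times the total variation of $h$. That is, $\sum x\lesssim\ell(\Lambda+L)$.

\textbf{Quiet batches in which $h<x/16$ throughout $W$.} Call $v\in J$ \emph{ordinary} if the pressure passes through $v$ without pausing. All but finitely many values are ordinary. At an ordinary value, neither service rule applies. At that moment
\[
z(G)\le h+y+20\cdot2y\le x/8.
\]
Apply the existence part of Lemma~\ref{lem:cand} to $G$ and the prefix of pending requests of age at least $\alpha$. We obtain a set $S$ with $|G|/2\le|S|\le|G|$ and $z(S)\le x/4$.

If $z(S)\le x/K$, then each $j\in S$ has $d(s,p_j)\le z(S)\le k\alpha/K$, and the cheap rule would apply. So $z(S)>x/K$, and $S$ is a candidate. Its class $(Z,w)$ and period $\pi$ satisfy
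\begin{equation}\label{eq:class}
\frac x{2K}<Z\le\frac x4,\qquad\frac{|G|}4<w\le|G|,\qquad\frac\alpha{2K}<\pi\le\alpha.
\end{equation}
Since $\pi\le\alpha\le v$ and the regular rule does not apply, (R1) or (R2) fails for $S$.

Call a regular service \emph{relevant} to $G$ if it starts in $W$ and its class satisfies \eqref{eq:class}. Let $Z_G$ be the sum of $Z$ over these services. A given service is relevant only to groups with $\pi\le\alpha<2K\pi$, and so to $O(\ell)$ groups. Hence the groups with $Z_G\ge x/8$ have $\sum x\lesssim\ell\calZ$.

Now suppose $Z_G<x/8$. If (R1) fails at $v$, then a relevant service was performed at a pressure $v'$ with $v\in[v',v'+\pi)$. These values $v$ have measure at most
\[
\sum_{\text{relevant}}\frac Zw\le\frac{4Z_G}{|G|}<\frac\alpha2.
\]
So (R2) fails on a set of ordinary values of measure at least $\alpha/2$. Each such $v$ has its own class $(Z,w)$ and period $\pi$, and satisfies
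\begin{equation}\label{eq:blocked}
d\bigl(c(t[v-\pi]),\,c(t[v])\bigr)>\mu Z=\mu\pi w\ge\mu\pi|G|/4.
\end{equation}

From the intervals $(v-\pi,v]$, greedily choose a maximal disjoint family, longest first. This is possible because only finitely many lengths occur. Tripling the chosen intervals about their centers covers all these values $v$, so their lengths sum to at least $\alpha/6$. They lie in $((i-1)\alpha,(i+1)\alpha]$, so by \eqref{eq:class} there are at most $4K$ of them.

The corresponding time intervals $[t[v-\pi],t[v]]$ lie in $W$ and have disjoint interiors. The two ends of such an interval lie in different rest intervals $Y_b$ and $Y_{b'}$ with $b<b'$. At the end of $Y_b$ and at the start of $Y_{b'}$, the curve $\gamma$ is at the two trail points in \eqref{eq:blocked}. Collecting these times for all chosen intervals gives a detour of $\gamma$ in $W$. It has at most $8K$ steps, and their distances sum to at least
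\[
\frac{\mu|G|}4\cdot\frac\alpha6=\frac{\mu x}{24}=2y.
\]
Since $\diam\,\gamma(W)\le y$, its excess is at least $y$. By Lemma~\ref{lem:detour}, these groups have $\sum y\lesssim\ell^2L$, and hence $\sum x\lesssim P\ell^2L$.

Adding up all cases gives $D\lesssim\ell(\calZ+\Lambda)+P\ell^3L$.
\end{proof}

\section{Conclusion and Future Work}

We have shown that a competitive ratio poly-logarithmic in the buffer size is achievable for reordering buffers, deterministically and with no dependence on the metric. This gives the derandomization that \cite{HHZ} anticipated, although by a different route than copy tree embeddings. We close with three questions.

First, what is the right exponent? We have not optimized ours, and it lies between $1/2$ and $5$. The largest loss in our analysis comes from the traveling batches in Lemma~\ref{lem:services}.

Second, does randomization help on general metrics as it does on uniform ones, where the ratio is $\Theta(\log\log k)$? We also do not know whether the line admits a constant ratio.

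Third, the detour lemma replaces a loss in the number of scales by a loss logarithmic in the number of open requests. It would be interesting to know whether it can do the same for online service with deadlines or delay, or for the dynamic facility location and matching problems raised in \cite{HHZ}.

\begin{thebibliography}{99}

\bibitem{ACER} A.~Adamaszek, A.~Czumaj, M.~Englert, and H.~R\"acke. Almost tight bounds for reordering buffer management. In \emph{STOC}, 2011.

\bibitem{AR} N.~Avigdor-Elgrabli and Y.~Rabani. An optimal randomized online algorithm for reordering buffer management. In \emph{FOCS}, 2013.

\bibitem{AGGP} Y.~Azar, A.~Ganesh, R.~Ge, and D.~Panigrahi. Online service with delay. In \emph{STOC}, 2017.

\bibitem{BCU} S.~Barman, S.~Chawla, and S.~Umboh. A bicriteria approximation for the reordering buffer problem. In \emph{ESA}, 2012.

\bibitem{Down} M.~Bienkowski, M.~B\"ohm, \L.~Je\.z, P.~Lasko\'s-Grabowski, J.~Marcinkowski, J.~Sgall, A.~Spyra, and P.~Vesel\'y. Logarithmic price of buffer downscaling on line metrics. \emph{Theoretical Computer Science}, 2018.

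\bibitem{Dubins} L.~E. Dubins. Rises and upcrossings of nonnegative martingales. \emph{Illinois Journal of Mathematics}, 1962.

\bibitem{ER} M.~Englert and H.~R\"acke. Reordering buffers with logarithmic diameter dependency for trees. In \emph{SODA}, 2017.

\bibitem{ERW} M.~Englert, H.~R\"acke, and M.~Westermann. Reordering buffers for general metric spaces. In \emph{STOC}, 2007.

\bibitem{EW} M.~Englert and M.~Westermann. Reordering buffer management for non-uniform cost models. In \emph{ICALP}, 2005.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{Journal of Computer and System Sciences}, 2004.

\bibitem{GS} I.~Gamzu and D.~Segev. Improved online algorithms for the sorting buffer problem on line metrics. \emph{ACM Transactions on Algorithms}, 2009.

\bibitem{Garg} N.~Garg. Saving an epsilon: a 2-approximation for the $k$-MST problem in graphs. In \emph{STOC}, 2005.

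\bibitem{HHZ} B.~Haeupler, D.~E. Hershkowitz, and G.~Zuzic. Deterministic tree embeddings with copies for algorithms against adaptive adversaries. arXiv:2102.05168, 2021.

\bibitem{Jones} P.~W. Jones. Rectifiable sets and the traveling salesman problem. \emph{Inventiones Mathematicae}, 1990.

\bibitem{KP} R.~Khandekar and V.~Pandit. Online sorting buffers on line. In \emph{STACS}, 2006.

\bibitem{KR} M.~Kohler and H.~R\"acke. Reordering buffer management with a logarithmic guarantee in general metric spaces. In \emph{ICALP}, 2017.

\bibitem{Loc} R.~M. \L ochowski. On a generalisation of the Hahn--Jordan decomposition for real c\`adl\`ag functions. \emph{Colloquium Mathematicum}, 2013.

\bibitem{RSW} H.~R\"acke, C.~Sohler, and M.~Westermann. Online scheduling for sorting buffers. In \emph{ESA}, 2002.

\bibitem{Schul} R.~Schul. Ahlfors-regular curves in metric spaces. \emph{Annales Academiae Scientiarum Fennicae Mathematica}, 2007.

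\bibitem{Tou} N.~Touitou. Improved and deterministic online service with deadlines or delay. In \emph{STOC}, 2023.

\end{thebibliography}

\end{document}
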